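# The free special Jordan algebra: a criterion for Jordan elements and a closed character formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a field of characteristic zero, we characterize the Jordan elements of a free associative algebra on any number of generators. We also compute the character of the free special Jordan algebra in closed form. These are the Jordan analogues of the theorems of Friedrichs and of Witt and Brandt on free Lie algebras.

## 1. Introduction

Let $K$ be a field of characteristic zero, $V$ a vector space with basis $x_1,\dots,x_D$, and $T$ the free unital associative algebra on $V$. The *free special Jordan algebra* $J\subset T$ is generated by $1$ and $V$ under $a\circ b=\frac12(ab+ba)$. Its elements are the *Jordan elements*. It lies in the space $H$ of elements fixed by the reversal of words $f\mapsto f^*$.

Which elements of $T$ are Jordan, and what is the character of $J$? For Lie elements both answers are classical [Re]. For Jordan elements the questions go back to Cohn's paper of 1954.

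### Previous results

* Cohn [Co] proved that $J=H$ exactly when $D\le3$. In general $H$ is generated by $J$ and the *tetrads* $abce+ecba$.
* Robbins [Ro] gave a criterion for the span of the left-normed products of generators. This is a proper subspace of $J$ already in degree 4.
* Zelmanov [Ze] found a nonzero ideal of $J$ whose elements "eat tetrads". It is central to his structure theory.
* Kashuba and Mathieu [KM] determined the space $H/J$ of "missing tetrads" in degrees at most 7, using Glennie's computations [Gl]. They conjectured a character formula for the free Jordan algebra, which Dotsenko and Hentzel [DH] disproved.
* Mashurov and Sartayev [MS] recently described the degree $n$ part of $J$ as the image of the Gram operator of a spanning family. This gives a membership test and expresses multiplicities as matrix ranks, which they computed for $n\le12$. As they note, it is an effective procedure and not a closed formula.

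To my knowledge, no closed formula valid in all degrees was known for any $D\ge4$.

### New results

Let $\mathcal T$ be the free associative superalgebra on the even letters $x_i$ and odd letters $\xi_i$. Define a homomorphism of algebras
$$\phi:T\to\mathcal T,\qquad \phi(f)=f(x_1+\xi_1,\dots,x_D+\xi_D).$$
A *Lie monomial* is a letter or an iterated supercommutator of letters. The *order* of a product of Lie monomials is
$$(\text{number of odd letters})-2\,(\text{number of brackets}).$$
Let $\mathcal T_{\le k}$ be the span of such products of order at most $k$.

**Theorem A.** *An element $f\in T$ is Jordan if and only if $f^*=f$ and $\phi(f)\in\mathcal T_{\le1}$. Moreover, for every $k\ge3$, $f$ is a linear combination of products of at most $k$ Jordan elements if and only if $\phi(f)\in\mathcal T_{\le k}$.*

Section 6 rewrites this criterion as explicit linear equations with coefficients $0,\pm1$.

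Write $GL(V)$-characters in terms of the power sums $p_i$. Let $N_i(y)=\frac1i\sum_{j\mid i}\mu(j)y^{i/j}$ be the necklace polynomial, and put
$$\Gamma=\prod_{i\ge1}\Big(1+\frac{p_i}{q^i+1+q^{-i}}\Big)^{-N_i(q^2)}\in\mathbb Q((q^{-1}))[[p_1,p_2,\dots]].$$
We write $[q^k]$ for the coefficient of $q^k$.

**Theorem B.** *The character of the free special Jordan algebra is*
$$\operatorname{ch}J=\frac12\Big(\frac1{1-p_1}+\frac{1+p_1}{1-p_2}\Big)-\sum_{j\ge1}[q^{4j}]\,\Gamma .$$

**Corollary C.**

1. *For $n\ge2$, the space $J(n)$ of multilinear Jordan elements of degree $n$ has dimension $n!/2-m_n$, where*
$$m_n=\sum_{j\ge1}[v^{n-4j}]\ \frac{(1+v^2)(1+2v^2)\cdots(1+(n-1)v^2)}{(1-v+v^2)^n}.$$
*In particular $\dim J(n)\sim n!/2$.*
2. *For every $D$, the Hilbert series of $J$ is rational. That of $H/J$ is a polynomial divided by $(1-z)^D(1-z^2)^{D(D+1)/2}$. For $D=4$ and $D=5$ it equals, respectively,*
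$$\frac{z^4}{(1-z)^4(1-z^2)^{10}},\qquad\frac{5z^4+25z^7+40z^8}{(1-z)^5(1-z^2)^{15}}.$$

The formula gives these values.

| $n$ | 4 | 5 | 6 | 7 | 8 | 9 | 10 | 11 |
|---|---|---|---|---|---|---|---|---|
| $m_n$ | 1 | 5 | 30 | 175 | 1113 | 7425 | 52705 | 393250 |
| $\dim J(n)$ | 11 | 55 | 330 | 2345 | 19047 | 174015 | 1761695 | 19565150 |

For $n\le7$ they agree with [KM]. For $n=8$, the free Jordan algebra has multilinear dimension $19089$ by [DH]. The difference, $42$, is the dimension of the $S_8$-module generated by Glennie's identity. The proofs use no computer calculation.

The free Jordan algebra is an extension of $J$ by the ideal of special identities. We do not determine that ideal. After Theorem B, it is the only unknown term in the character sought in [KM].

### Method

We filter $T$ by the number of Jordan factors. From the fourth step on, the graded pieces agree with those of a Poisson superalgebra (§3). That superalgebra is built from Kähler differentials of an algebra which is essentially the algebra of closed differential forms (§4). Castelnuovo–Mumford regularity then shows that these pieces have no torsion, and computes them (§5).

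Formula (1) below is the Fedosov product, as in [CQ]. Formula (2) is a form of Kantor's double of a Poisson superalgebra, whose relation to quantization was studied by Shestakov [Sh]. We use the Koszul sign rule throughout, and $[\ ,\ ]$ is the supercommutator.

## 2. The symbol map

Let $d$ be the odd derivation of $\mathcal T$ with $dx_i=\xi_i$ and $d\xi_i=0$. Put $W=V\oplus dV$.

A product of $r$ Lie monomials with $n$ letters, $m$ of them odd, has order $m-2(n-r)$. For fixed $n$ and $m$, the filtration by order is therefore the reindexed PBW filtration of $\mathcal T=U(\operatorname{Lie}W)$. Its associated graded algebra is the free Poisson superalgebra
$$A=\operatorname{Sym}(\operatorname{Lie}W)=\bigoplus_kA_k .$$
The Poisson bracket lowers order by 2, and $d$ raises it by 1.

For even $\alpha\in\mathcal T$ put $\hat\alpha=\alpha+d\alpha$. Then
$$\hat\alpha\hat\beta=(\alpha\beta+d\alpha\,d\beta)^{\wedge},\qquad \hat\alpha\circ\hat\beta=\big(\alpha\circ\beta+\tfrac12[d\alpha,d\beta]\big)^{\wedge}.\tag1$$
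By induction, every $a\in J$ satisfies $\phi(a)=\hat\alpha$ for an even $\alpha\in\mathcal T_{\le0}$. In particular $\phi(J)\subset\mathcal T_{\le1}$. If $\kappa(a)\in A_0$ denotes the class of $\alpha$, then
$$\kappa(a\circ b)=\kappa(a)\kappa(b)+\tfrac12\{d\kappa(a),d\kappa(b)\}.\tag2$$

Let $F_k\subset T$ be the span of the products of at most $k$ Jordan elements, with $F_0=K$. Put $G_k=F_k/F_{k-1}$ and $G=\bigoplus G_k$. Since $\phi(F_k)\subset\mathcal T_{\le k}$, we get a homomorphism of graded algebras
$$\sigma:G\to A,\qquad \sigma(a)=d\kappa(a)\quad\text{for }a\in G_1=J/K.$$

Regard $\mathfrak p=J/K$ as an odd space, and let $\Lambda$ be its exterior algebra. Put
$$\mathcal R=\ker\big(\Lambda^2\to T,\ a\wedge b\mapsto ab-ba\big),\qquad\Omega=\Lambda/(\mathcal R).$$
Thus $\Omega^2=[J,J]$. Since $ab\equiv\frac12(ab-ba)$ modulo $J$, there is a surjection $\Omega\to G$.

Using commutators in $T$, define an operation on $J$, and hence on $\mathfrak p$, by
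$$\tau(a,b;c)=\tfrac12[[a,b],c]=2\big(a\circ(b\circ c)-b\circ(a\circ c)\big).$$
We claim that
$$\sigma\tau(a,b;c)=\sigma a\,\{\sigma b,\sigma c\}-\sigma b\,\{\sigma a,\sigma c\}.\tag3$$
Write $\phi(a)=\hat\alpha$, $\phi(b)=\hat\beta$ and $\phi(c)=\hat\gamma$. By (1), $\phi([a,b])=\hat\eta$ with $\eta=[\alpha,\beta]+d\alpha\,d\beta-d\beta\,d\alpha$. The class of $\eta$ in $A_2$ is $2\sigma a\,\sigma b$, and $d\eta=d[\alpha,\beta]$ has order at most $-1$. The odd part of $\phi([[a,b],c])$ is $[\eta,d\gamma]+[d\eta,\gamma]$. Its class in $A_1$ is $2\{\sigma a\,\sigma b,\sigma c\}$, which proves (3).

Let $P$ be the Poisson superalgebra generated by the odd space $\mathfrak p$, subject to the relations
$$\mathcal R=0,\qquad \tau(a,b;c)=a\{b,c\}-b\{a,c\}.\tag4$$
Here elements of $\mathcal R$ are read as sums of products. Grade $P$ by order, giving order 1 to $\mathfrak p$ and order $-2$ to the bracket. By (3), $\sigma$ extends to a Poisson homomorphism $P\to A$. The composites $\Omega\to P\to A$ and $\Omega\to G\to A$ agree.

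Both theorems will follow from the next two propositions.

**Proposition 1.** *The map $\Omega^k\to P_k$ is bijective for $k\ge4$.*

**Proposition 2.** *For $k\ge2$, the map $P_k\to A_k$ is injective, and*
$$\operatorname{ch}P_k+\operatorname{ch}P_{k+1}=(-1)^k[q^k]\Gamma.$$

## 3. Proof of Proposition 1

In this section $a,b,c,e,f\in\mathfrak p$, and juxtaposition is the supercommutative product. We construct a left inverse of $\Omega^k\to P_k$ by making $P$ act on a module that contains $\Omega^{\ge4}$.

### 3.1. Two identities

The map $\Delta_{ab}=\tau(a,b;\cdot)$ comes from an inner derivation of $T$ that preserves $J$. Hence it acts by derivations on $\Lambda$ and $\Omega$, and it is a derivation of the operation $\tau$. Antisymmetry of the commutator in $[J,J]$ gives
$$\Delta_{ab}(ce)+\Delta_{ce}(ab)=0\quad\text{in }\Omega^2.\tag5$$

Define $Q_{ab}:\Lambda^2\to\Omega^2$, symmetric and bilinear in $a,b$, by
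$$Q_{aa}(ce)=\tfrac12\big(\tau(c,a;a)\,e+c\,\tau(e,a;a)+\tau(c,e;a)\,a\big).$$
Substituting (4) gives
$$Q_{ab}(ce)=\{a,b\}\,ce\quad\text{in }P.\tag6$$

**Lemma 3.** *In $\Omega$:*

(i) $\tau(a,b;c)\,e=Q_{bc}(ae)-Q_{ac}(be)$;

(ii) *$Q_{ab}(ce)f$ is alternating in $c,e,f$.*

*Proof.* (i) Since $\Omega^2=[J,J]$, this is a multilinear Lie identity of degree 4. It suffices to check it on four free generators. The multilinear Lie polynomials form a subspace of $\Omega^2$ of dimension 6. By (6), its image in $A$ contains the six independent elements $\{\xi_i,\xi_j\}\xi_k\xi_l$, so it embeds in $A$. The two sides of (i) have the same image by (4) and (6).

(ii) It suffices to prove $Q_{aa}(cb)\,b=0$. Put
$$X_0=ab\,\tau(a,b;c),\qquad X_1=ab\,\tau(c,b;a),\qquad X_2=ab\,\tau(a,c;b),$$
$$X_3=ca\,\tau(a,b;b),\qquad X_4=cb\,\tau(a,b;a).$$
The Jacobi identity gives $X_0=X_1+X_2$. By (5),
$$\begin{aligned}
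0&=c\,\Delta_{ab}(ab)=X_3-X_4,\\
0&=a\big(\Delta_{cb}(ab)+\Delta_{ab}(cb)\big)=-X_0-X_1-X_3,\\
0&=b\big(\Delta_{ac}(ab)+\Delta_{ab}(ac)\big)=-X_0-X_2+X_4.
\end{aligned}$$
Adding these gives $3X_0=0$. Hence $2Q_{aa}(cb)\,b=X_4+X_1=X_3+X_1=0$. ∎

By (ii), for $k\ge2$ we may define $Q_{ab}:\Lambda^k\to\Omega^k$ and $\iota_a:\Lambda^{k+1}\to\Omega^k$ by
$$Q_{ab}(c_1\cdots c_k)=Q_{ab}(c_1c_2)c_3\cdots c_k,\qquad
\iota_a(c_0\cdots c_k)=\sum_i(-1)^iQ_{ac_i}(c_0\cdots\widehat{c_i}\cdots c_k).$$

**For $k\ge4$, both maps descend to $\Omega$.** For $Q_{ab}$, this holds because $Q_{ab}(\omega\rho)=Q_{ab}(\omega)\rho=0$ when $\rho\in\mathcal R$ and $\deg\omega\ge2$. For $\iota_a$, part (i) gives
$$\iota_a(bc\,\omega)=-\tau(b,c;a)\,\omega+bc\,\iota_a(\omega)\qquad(\deg\omega\ge3).$$
Both terms vanish when $bc$ is replaced by an element of $\mathcal R$.

### 3.2. A module defined in all degrees

For $k\in\mathbb Z$, let $\widetilde M^k$ be the space of linear maps $m:\Lambda^{\ge4-k}\to\Omega$ of degree $k$ with $m(c\omega)=c\,m(\omega)$. For $k\ge4$, evaluation at $1$ identifies $\widetilde M^k$ with $\Omega^k$. Let $\mathbf 1\in\widetilde M^0$ be the projection.

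Define operators of degrees $1,0,-1$ on $\widetilde M=\bigoplus\widetilde M^k$ by
$$(\varepsilon_am)(\omega)=m(\omega a),\qquad(Q_{ab}m)(\omega)=Q_{ab}(m(\omega)),$$
$$(\iota_am)(c_1\cdots c_s)=(-1)^s\Big(\iota_a\big(m(c_1\cdots c_s)\big)+\sum_{i=1}^s(-1)^iQ_{ac_i}\big(m(c_1\cdots\widehat{c_i}\cdots c_s)\big)\Big).$$
On the right, $Q$ is applied only to $\Omega^{\ge4}$ and $\iota$ only to $\Omega^{\ge5}$. The map $\iota_am$ belongs to $\widetilde M$ because $\iota_a(c\omega)=Q_{ac}\omega-c\,\iota_a\omega$. The parity of an operator is the parity of its degree. Direct substitution gives
$$[\varepsilon_a,\varepsilon_b]=0,\qquad[\iota_a,\varepsilon_b]=Q_{ab},\qquad[Q_{ab},\varepsilon_c]=0,\qquad\iota_a\mathbf 1=0.\tag7$$
In particular $\varepsilon$ extends to an action of $\Lambda$. Also $Q_{ab}(\omega\mathbf 1)=(Q_{ab}\omega)\mathbf 1$ for $\deg\omega\ge2$.

Let $M$ be the subspace generated from $\mathbf 1$ by these operators. It has two properties.

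**(M1)** *$M^k=\Lambda^k\mathbf 1$ for $k\ge2$.* By (7), in any word in the operators we can move the $\varepsilon$'s to the right. The remaining operators do not raise degree. They preserve $\Lambda\mathbf 1$ as long as the resulting degree is at least 2.

**(M2)** *An element of degree less than 4 that is killed by all $\varepsilon_a$ is zero.* This is immediate from the definition.

The proof of (M1) also applies to $P$. Indeed, $P$ is generated from $1$ by multiplication by $a$, the operators $\{a,\cdot\}$, and multiplication by $\{a,b\}$. These satisfy (7), and we have (6). Hence **$\Omega^k\to P_k$ is surjective for $k\ge2$.** It remains to prove injectivity.

**Lemma 4.** *Let $\theta$ be an operator on $M$, homogeneous of degree at most 2, that supercommutes with all $\varepsilon_a$. If $\theta\mathbf 1=0$, or more generally if $\varepsilon_a\varepsilon_b\theta\mathbf 1=0$ for all $a,b$, then $\theta=0$.*

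*Proof.* By (M2), $\theta\mathbf 1=0$. By (M1), $\theta$ kills $M^{\ge2}$. For $m\in M^k$ with $k<2$ we get $\Lambda^{2-k}\theta m=0$. This equation lies in degree at most 4, so repeated use of (M2) gives $\theta m=0$. ∎

Lemma 4 and Lemma 3(i) give the following identities on $M$:
$$\varepsilon(\mathcal R)=0,\qquad \varepsilon_c\varepsilon_eQ_{ab}=\varepsilon\big(Q_{ab}(ce)\big),\qquad\varepsilon_{\tau(a,b;c)}=\varepsilon_aQ_{bc}-\varepsilon_bQ_{ac}.\tag8$$

The derivation $\Delta=\Delta_{ab}$ acts on $\widetilde M$ by $m\mapsto\Delta\circ m-m\circ\Delta$, and it kills $\mathbf 1$. All our operators are built from $\tau$ and the product. Hence $[\Delta,\varepsilon_c]=\varepsilon_{\Delta c}$ and $[\Delta,\iota_c]=\iota_{\Delta c}$, and $\Delta$ preserves $M$.

By (7), (8) and Lemma 4, $\Delta_{ab}=\varepsilon_a\iota_b-\varepsilon_b\iota_a$ on $M$. Taking the commutator with $\iota_c$ gives
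$$\iota_{\tau(a,b;c)}=\varepsilon_a[\iota_b,\iota_c]+Q_{bc}\iota_a-\varepsilon_b[\iota_a,\iota_c]-Q_{ac}\iota_b.\tag9$$

### 3.3. The action of $P$

Let $\mathcal C_1$ be the span of the $\varepsilon_a$. Let $\mathcal C_{n+1}$ be the span of the $[\iota_a,\theta]$ with $\theta\in\mathcal C_n$. Operators in $\mathcal C_n$ have degree $2-n$, and $\mathcal C_2$ is spanned by the $Q_{ab}$.

**Lemma 5.** *$[\mathcal C_m,\mathcal C_n]=0$ for all $m,n$.*

*Proof.* Induct on $s=m+n$. The cases $s\le3$ are in (7). Let $s\ge4$. For $i+j=s-1$, apply $[\iota_a,\cdot]$ to $[\mathcal C_i,\mathcal C_j]=0$. This gives $[\mathcal C_{i+1},\mathcal C_j]=[\mathcal C_i,\mathcal C_{j+1}]$.

It therefore suffices to treat $[\theta,Q_{ab}]$ with $\theta\in\mathcal C_{s-2}$. By induction, $\theta$ supercommutes with the $\varepsilon$'s. So does $[\theta,Q_{ab}]$, and (8) gives $\varepsilon_c\varepsilon_e[\theta,Q_{ab}]=0$. Apply Lemma 4. ∎

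Thus the $\mathcal C_n$ generate a unital supercommutative algebra $\mathcal C$, on which the $\partial_a=[\iota_a,\cdot]$ are derivations. Let $\mathcal L$ be the free Lie superalgebra on the odd space $\mathfrak p$. Extend $a\mapsto\partial_a$ to an action $\ell\mapsto\partial_\ell$ of $\mathcal L$ on $\mathcal C$.

**Lemma 6.** *There is a linear map $\psi:\mathcal L\to\mathcal C$ with $\psi(a)=\varepsilon_a$ and $\psi([\ell,\ell'])=\partial_\ell\psi(\ell')$.*

*Proof.* Since $\mathcal L$ is free, there is a linear map $\nu:\mathcal L\to\mathcal C$ with $\nu(a)=\varepsilon_a$ and
$$\nu([\ell,\ell'])=\partial_\ell\nu(\ell')-(-1)^{|\ell||\ell'|}\partial_{\ell'}\nu(\ell).$$
Put $\psi(\ell)=\nu(\ell)/n$ for $\ell$ of length $n$, and
$$\beta(\ell,\ell')=\partial_\ell\psi(\ell')+(-1)^{|\ell||\ell'|}\partial_{\ell'}\psi(\ell).$$
If $\beta(\ell,\ell')=0$, the formula for $\nu$ gives $\psi([\ell,\ell'])=\partial_\ell\psi(\ell')$. We prove $\beta=0$ by induction on the total length $s$.

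For $s=2$ we have $\beta(a,b)=Q_{ab}-Q_{ba}=0$. In particular $\psi([a,b])=Q_{ab}$.

Let $s\ge3$. Applying $\partial_a$ to the identity $\beta(\ell,\ell')=0$ in length $s-1$ gives
$$\beta([a,\ell],\ell')+(-1)^{|\ell|}\beta(\ell,[a,\ell'])=0.$$
So it suffices to fix $\ell$ of length $s-2$ and prove that
$$\gamma(b,c):=\beta([b,c],\ell)=\partial_{[b,c]}\psi(\ell)+\partial_\ell Q_{bc}$$
vanishes. Write $\tau=\tau(a,b;c)$. Since $\mathcal C$ is supercommutative, (9) gives
$$\partial_\tau\psi(\ell)=\big(\varepsilon_a\partial_{[b,c]}\psi(\ell)+Q_{bc}\partial_a\psi(\ell)\big)-(a\leftrightarrow b).$$
By induction, $\partial_f\psi(\ell)=-(-1)^{|\ell|}\partial_\ell\varepsilon_f$ for every $f\in\mathfrak p$. So applying $\partial_\ell$ to the last identity of (8) gives
$$\partial_\tau\psi(\ell)=\big(-\varepsilon_a\partial_\ell Q_{bc}+Q_{bc}\partial_a\psi(\ell)\big)-(a\leftrightarrow b).$$
Subtracting, we get $\varepsilon_a\gamma(b,c)=\varepsilon_b\gamma(a,c)$. As $\gamma$ is symmetric, $\varepsilon_a\gamma(b,c)$ is symmetric in all three variables. Hence
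$$\varepsilon_c\varepsilon_e\gamma(a,a)=\varepsilon_c\varepsilon_a\gamma(e,a)=-\varepsilon_a\varepsilon_a\gamma(c,e)=0.$$
Lemma 4 gives $\gamma=0$. ∎

Extend $\psi$ to an algebra homomorphism from the free Poisson superalgebra $\operatorname{Sym}(\mathcal L)$ to $\mathcal C$. It satisfies $\psi(\{\ell,p\})=\partial_\ell\psi(p)$, so its kernel is a Poisson ideal. By (8), the kernel contains the relations (4).

Thus $p\mapsto\psi(p)\mathbf 1$ is defined on $P$. For $k\ge4$, the composite $\Omega^k\to P_k\to M^k=\Omega^k$ is the identity. This proves Proposition 1. ∎

## 4. From $P$ to closed differential forms

Let $C$ and $B$ be the quotients of $P$ and $A$ by the ideals generated by all brackets. Then
$$C=\Omega/\big(\tau(a,b;c):a,b,c\in\mathfrak p\big),$$
and $B=\operatorname{Sym}(W)$ is the de Rham algebra of $R=\operatorname{Sym}(V)$. We call their gradings *weight*. On $B$, the weight is the form degree.

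Write $\langle a\rangle\in C_1$ for the class of $a\in J$. By (2), the map $C\to B$ sends $\langle a\rangle$ to the differential of the image of $a$ in $R$. By the Poincaré lemma, its image is the algebra $Z$ of closed forms.

**Lemma 7.** *The surjection $C\to Z$ is bijective in every weight $w\ne1$.*

*Proof.* In $C$ we have $\langle1\rangle=0$ and $\langle(a\circ b)\circ c\rangle=\langle a\circ(b\circ c)\rangle$. Polarizing $[a^2,a]=0$ gives
$$\langle a\circ b\rangle\langle c\rangle+\langle b\circ c\rangle\langle a\rangle+\langle c\circ a\rangle\langle b\rangle=0.\tag{10}$$
The kernel of $J\to R$ is the ideal generated by associators. Its image in $C_1$ is therefore spanned by the elements
$$\rho(a,b,c,e)=\langle e\circ\tau(a,b;c)\rangle=2\langle(e\circ a)\circ(b\circ c)\rangle-2\langle(e\circ b)\circ(a\circ c)\rangle.$$
This expression is skew in $a,b$, skew in $c,e$, and symmetric under exchange of the two pairs. Its cyclic sum over $a,b,c$ is zero.

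Apply (10) to $e$, $\tau(a,b;c)$ and $y$. It shows that $\rho(a,b,c,e)\langle y\rangle$ is skew in $e,y$. By the symmetries of $\rho$, this product is alternating in all five variables. The cyclic sum then shows that it is zero.

Hence, for $w\ge2$, the product $\langle a_1\rangle\cdots\langle a_w\rangle$ depends only on the images of the $a_i$ in $R$. Relation (10) is the Leibniz rule needed to define a surjection
$$B_{w-1}/dB_{w-2}\to C_w,\qquad r_1\,dr_2\cdots dr_w\mapsto\langle r_1\rangle\cdots\langle r_w\rangle.$$
Its composite with $C_w\to Z_w$ is $d$, which is bijective by the Poincaré lemma. ∎

Filter $P$ by the spans of the Poisson monomials with at least $b$ brackets. The $b$-th quotient is spanned by products $c\,\ell_1\cdots\ell_r$. Here $c\in C$, and the $\ell_i$ are Lie monomials of length at least 2 in elements of $C$, with $b$ brackets in total. Their total number of arguments is
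$$t=b+r\le2b.$$
Filter this quotient again, by the spans of such products with at least $r$ Lie factors. Call the resulting quotients $\operatorname{gr}^{b,r}P$. Both filtrations are finite in each degree in $V$.

By the Leibniz rule, a Lie monomial is a derivation in each argument, modulo products of two Lie monomials of length at least 2. So $\ell_1\cdots\ell_r$, viewed in $\operatorname{gr}^{b,r}P$, is a derivation in each of its $t$ arguments.

Let $E_C$ be the module of Kähler differentials of $C$, with even universal derivation of weight zero. Let $\mathcal S_{b,r}$ be the degree $t$ part of the functor $U\mapsto\operatorname{Sym}^r(\operatorname{Lie}_{\ge2}U)$. It is a finite sum of Schur functors, and we apply it to $C$-modules using $\otimes_C$. We have obtained a natural surjection
$$\mathcal S_{b,r}(E_C)\longrightarrow\operatorname{gr}^{b,r}P,\tag{11}$$
which sends weight $w$ to order $w-2b$.

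The same construction applies to $A$, compatibly with $P\to A$. There the map $\mathcal S_{b,r}(E_B)\to\operatorname{gr}^{b,r}A$ is bijective, because $E_B=B\otimes W$ and $A=B\otimes\operatorname{Sym}(\operatorname{Lie}_{\ge2}W)$.

## 5. Proof of Proposition 2

### 5.1. Passing to odd variables

In each degree $n$ in $V$, all the objects of §4 are polynomial functors of $V$, and all the maps are natural. They are given by representations of $S_n$, so they can be evaluated on superspaces. Evaluation is exact and preserves tensor products. On a purely odd space of dimension $D\ge n$, it transposes Young diagrams and loses no information in degree $n$.

We may therefore assume in this section that **$V$ is purely odd**, of arbitrary dimension $D\ge1$, and use supercharacters $\operatorname{sch}$.

Now the $u_i=dx_i$ are even. Both $C$ and $B$ are algebras over $O=K[u_1,\dots,u_D]$, and $(B,d)$ is the Koszul complex of $O$. Put $\mathfrak m=(u_1,\dots,u_D)$. A module is *torsion* if it vanishes after inverting each $u_i$.

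Invert $u_1$, and put $\theta=x_1/u_1$ and $x_j'=x_j-u_j\theta$ for $j\ge2$. In these coordinates $d=\partial/\partial\theta$. By Lemma 7,
$$C[u_1^{-1}]=O[u_1^{-1}]\otimes\Lambda(x_2',\dots,x_D'),\qquad B[u_1^{-1}]=C[u_1^{-1}]\otimes\Lambda(\theta).\tag{12}$$
The same holds for each $u_i$.

Let $\Pi$ be an odd line of weight $-1$ with trivial $GL(V)$-action. By (12), the sequences
$$0\to C\to B\xrightarrow{d}\Pi\otimes Z\to0,\qquad0\to B\otimes_CE_C\to B\otimes W\to\Pi\otimes B\to0\tag{13}$$
become split exact after inverting any $u_i$. The last map of the second sequence is induced by the derivation $d$. In particular, **the kernel of $E_C^{\otimes t}\to E_B^{\otimes t}$ is torsion**, where the tensor powers are over $C$ and $B$ respectively.

### 5.2. Regularity

Call a weight-graded $O$-module $N$ *$s$-regular* if its local cohomology satisfies $H^i_{\mathfrak m}(N)_w=0$ whenever $w+i>s$.

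For direct sums of finitely generated modules, this is equivalent to having a free resolution whose $p$-th term is generated in weights at most $s+p$ [Ei, Ch. 4]. The modules to which we apply this are such direct sums: split them by the value of (degree in $V$) minus (weight).

**Lemma 8.** *For every $t\ge0$, the module $E_C^{\otimes t}$ is $(t+1)$-regular.*

*Proof.* **Step 1: $C$ is 1-regular.** The module $Z$ is the direct sum of $O$ and the higher cycle modules of the Koszul complex. The latter are generated in weight 1 and have linear resolutions, given by tails of the Koszul complex. So $Z$ is 1-regular. The kernel of $C\to Z$ is concentrated in weight 1, so $C$ is 1-regular too.

**Step 2: $C$ is Koszul.** Let $N$ be an $s$-regular $C$-module that vanishes in weights below $s$. Then $C\otimes N_s\to N$ is onto. Its kernel vanishes in weights at most $s$. By Step 1 and the long exact sequence of local cohomology, the kernel is $(s+1)$-regular.

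Starting with $N=K$ and iterating, we obtain a linear free resolution of $K$ over $C$. Thus $\operatorname{Tor}^C_p(K,K)$ is concentrated in weight $p$.

**Step 3: a linear complex for $E_C$.** We use the following standard facts about the Harrison complex $\mathbb L$ in characteristic zero [Lo, §§3.5, 4.2, 4.5, 5.4]. They hold for graded-commutative algebras with the usual signs.

* $\mathbb L$ is a complex of free $C$-modules. It is a direct summand of the normalized Hochschild complex, indexed so that $\mathbb L_p\subset C\otimes(C/K)^{\otimes(p+1)}$.
* $H_0(\mathbb L)=E_C$.
* Its homology commutes with localization. It vanishes in positive degrees for a localization of a free supercommutative algebra.

The complex $K\otimes_C\mathbb L$ is a summand of the shifted bar complex. By Step 2, its $p$-th homology $Y_p$ is concentrated in weight $p+1$. After cancelling contractible summands, we may therefore assume $\mathbb L_p=C\otimes Y_p$. By (12), $\mathbb L[u_i^{-1}]$ is a free resolution of the free module $E_C[u_i^{-1}]$, so it splits.

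**Step 4: tensoring with $E_C$ raises regularity by at most 1.** We use the argument of [GLP]. Let $N$ be an $s$-regular $C$-module, and consider $\mathbb L\otimes_CN$. Its $p$-th term $Y_p\otimes N$ is $(s+p+1)$-regular. Its zeroth homology is $E_C\otimes_CN$, and its higher homology is torsion.

Split this complex into short exact sequences. Torsion modules have no higher local cohomology, and $H^j_{\mathfrak m}=0$ for $j>D$. It follows that $H^i_{\mathfrak m}(E_C\otimes_CN)_w$ vanishes whenever $H^{i+p}_{\mathfrak m}(Y_p\otimes N)_w=0$ for all $p\ge0$. This holds when $w+i>s+1$.

The lemma follows by induction from Step 1. ∎

### 5.3. Injectivity

By Lemma 8, all local cohomology of $E_C^{\otimes t}$ vanishes in weights $w\ge t+2$. In particular there is no torsion in those weights, so $E_C^{\otimes t}\to E_B^{\otimes t}$ is injective there. Schur functors are direct summands of tensor powers, so both statements hold for $\mathcal S_{b,r}(E_C)$.

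Order $k\ge2$ corresponds to weight $w=k+2b\ge t+2$. Thus the composite
$$\mathcal S_{b,r}(E_C)_{k+2b}\twoheadrightarrow(\operatorname{gr}^{b,r}P)_k\to\operatorname{gr}^{b,r}A$$
is injective. Consequently
$$\mathcal S_{b,r}(E_C)_{k+2b}\cong(\operatorname{gr}^{b,r}P)_k\qquad(k\ge2),\tag{14}$$
and $P_k\to A_k$ is injective on associated graded spaces. Hence it is injective.

### 5.4. The character

For a $GL(V)$-equivariant module $N$, put
$$\chi_w(N)=\operatorname{sch}N_w-\sum_i(-1)^i\operatorname{sch}H^i_{\mathfrak m}(N)_w.$$
This is additive in exact sequences and vanishes on torsion modules.

We use plethystic notation, with $q$ recording weight and $p_i[q]=q^i$. Write $\operatorname{Exp}=\exp\sum_ip_i/i$. If $X=\operatorname{sch}V$, then $W$ has class $(1-q)X$ and $\Pi$ has class $-q^{-1}$.

Take $N=\mathcal S_{b,r}(E_C)$ and $w\ge t+2$. The first sequence of (13), with the vanishing in §5.3, gives
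$$\chi_w(B\otimes_CN)=\chi_w(N)-\chi_{w+1}(N)=\operatorname{sch}N_w-\operatorname{sch}N_{w+1}.$$

Next, apply $\mathcal S_{b,r}$ over $B$ to the two-term complex $B\otimes W\to\Pi\otimes B$. By the second sequence of (13), the natural map from $B\otimes_CN$ to the resulting complex is a quasi-isomorphism after inverting any $u_i$. The terms of that complex are free $O$-modules generated in weights at most $t$. They have no local cohomology in weight $w$. Hence
$$\operatorname{sch}N_w-\operatorname{sch}N_{w+1}=[q^w]\Big(\operatorname{Exp}[(1-q)X]\ \mathcal S_{b,r}[Y]\Big),\qquad Y=(1-q)X+q^{-1}.$$

Put $w=k+2b$, sum over $b$ and $r$, and use (14). For $k\ge2$ we obtain
$$\operatorname{sch}P_k-\operatorname{sch}P_{k+1}=[q^k]\operatorname{Exp}\Big[(1-q)X+\sum_{m\ge2}q^{2-2m}\operatorname{Lie}_m[Y]\Big].\tag{15}$$
Taking $D$ arbitrarily large, this is an identity of symmetric functions. For even $V$, the space $P_k$ has parity $k$, so the left side is $(-1)^k(\operatorname{ch}P_k+\operatorname{ch}P_{k+1})$.

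It remains to identify the series in (15) with $\Gamma$. The character of the free Lie algebra is $\sum_m\operatorname{Lie}_m=-\sum_j\frac{\mu(j)}j\log(1-p_j)$, see [Re]. It gives
$$\mathcal P[U]:=\operatorname{Exp}\Big[\sum_{m\ge1}q^{2-2m}\operatorname{Lie}_m[U]\Big]=\prod_{i\ge1}\big(1-q^{-2i}p_i[U]\big)^{-N_i(q^2)}.$$
Since $\operatorname{Lie}_m[q^{-1}]=0$ for $m\ge2$, the series in (15) is $\mathcal P[Y]/\mathcal P[q^{-1}]$. Finally,
$$\frac{1-q^{-2i}\big((1-q^i)p_i+q^{-i}\big)}{1-q^{-3i}}=1+\frac{p_i}{q^i+1+q^{-i}}.$$
So the series is $\Gamma$. This proves Proposition 2. ∎

## 6. The theorems and their consequences

We return to even $V$. For $k\ge4$, Propositions 1 and 2 show that $\Omega^k\to G_k\to A_k$ is injective. The first map is onto. Therefore
$$G_k\cong P_k\quad\text{and}\quad\sigma:G_k\to A_k\text{ is injective}\qquad(k\ge4).\tag{16}$$

**Proof of Theorem A.** By (16), if $f\in F_l\setminus F_{l-1}$ with $l\ge4$, then $\phi(f)\notin\mathcal T_{\le l-1}$. Hence $F_k=\phi^{-1}(\mathcal T_{\le k})$ for $k\ge3$.

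For $a,b,c\in J$ we have
$$abc+cba=2\big((a\circ b)\circ c+(c\circ b)\circ a-(a\circ c)\circ b\big)\in J.$$
So $H\cap F_3=J$. Thus any $f\in H$ with $\phi(f)\in\mathcal T_{\le1}$, or even $\phi(f)\in\mathcal T_{\le3}$, is Jordan. The converse was shown in §2. ∎

**Proof of Theorem B.** Reversal acts on $G_k$ by $(-1)^{k(k-1)/2}$. Since $H\cap F_3=J$,
$$\operatorname{ch}(H/J)=\sum_{j\ge1}(\operatorname{ch}G_{4j}+\operatorname{ch}G_{4j+1})=\sum_{j\ge1}[q^{4j}]\Gamma$$
by (16) and Proposition 2. The degree $n$ part of $H$ has character $\frac12\big(p_1^n+p_2^{\lfloor n/2\rfloor}p_1^{\,n-2\lfloor n/2\rfloor}\big)$. Summing over $n$ gives the first term of the formula. ∎

**Proof of Corollary C.** (1) The multilinear dimension is $n!$ times the coefficient of the monomial $p_1^n$. With $q=-1/v$,
$$n!\,[p_1^n]\Gamma=(-1)^n\frac{q^2(q^2+1)\cdots(q^2+n-1)}{(q+1+q^{-1})^n}=v^{-n}\frac{\prod_{i=1}^{n-1}(1+iv^2)}{(1-v+v^2)^n}.$$
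This gives the formula for $m_n$.

In degrees at most $n$, the coefficients of $\prod(1+iv^2)$ are at most $2^nn^{n/2}$. Those of $(1-v+v^2)^{-n}$ are at most $4^n$ in absolute value, since $(1-v+v^2)^{-1}$ has coefficients $0,\pm1$. Hence $m_n\le n^28^nn^{n/2}=o(n!)$.

(2) The term $q^{2-2m}\operatorname{Lie}_m[Y]$ in (15) has degree at most $2-m$ in $q$. Using the terms $m=2,3$, the argument of $\operatorname{Exp}$ is
$$-qX+\big(X+\operatorname{Sym}^2[X]\big)-q^{-1}\big(X^2+\operatorname{Lie}_3[X]\big)+O(q^{-2}),$$
and each coefficient has bounded degree in $X$. Setting $p_i=Dz^i$ gives
$$\Gamma=\frac{(1-qz)^D}{(1-z)^D(1-z^2)^{D(D+1)/2}}\Big(1+\sum_{i\ge1}c_i(z)q^{-i}\Big).$$
The $c_i$ are polynomials, and $c_1=-D^2z^2-\frac{D^3-D}3z^3$. Only the coefficients of $q^{4j}$ with $4j\le D$ contribute to Theorem B. All the assertions follow. ∎

Theorem A also gives a Jordan analogue of Ree's shuffle criterion for Lie elements. For an ordering $\pi$ of $\{1,\dots,n\}$ and a subset $I$, let $\operatorname{sgn}(\pi|_I)$ be the sign of the induced ordering of $I$.

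**Corollary D.** *A multilinear element $f=\sum_\pi f_\pi x_{\pi(1)}\cdots x_{\pi(n)}$ is Jordan if and only if $f^*=f$ and*
$$\sum_{\pi\text{ a shuffle of }w_1,\dots,w_r}\operatorname{sgn}(\pi|_I)\,f_\pi=0$$
*for every $I\subset\{1,\dots,n\}$ and every family of $r>n-\lfloor|I|/2\rfloor$ nonempty words $w_1,\dots,w_r$ that together use each index exactly once.*

*Proof.* Let $f_I$ be the component of $\phi(f)$ whose odd letters are indexed by $I$. It has order at most 1 exactly when it lies in step $n-\lfloor|I|/2\rfloor$ of the PBW filtration. In characteristic zero, this means that it is killed by the reduced iterated coproducts with more than that many factors. The displayed sum is, up to sign, the coefficient of $w_1\otimes\cdots\otimes w_r$ in such a coproduct. ∎

Finally, we determine which tetrads are Jordan. Say that $a\in J$ *eats tetrads* if $abce+ecba\in J$ for all $b,c,e\in J$.

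**Corollary E.** *For $a,b,c,e\in J$, the tetrad $abce+ecba$ is Jordan if and only if $\sigma(a)\sigma(b)\sigma(c)\sigma(e)=0$. With infinitely many generators, $a$ eats tetrads if and only if $d\kappa(a)=0$, and the largest ideal of $J$ consisting of such elements is $\ker\kappa$.*

*Proof.* The first statement follows from (16) and $H\cap F_3=J$. Taking $b,c,e$ to be new generators gives the second.

By (2), $\ker\kappa$ is an ideal, and its elements eat tetrads. Conversely, suppose that $a$ and $a\circ y$ both eat tetrads, where $y$ is a new generator. Then $0=d\kappa(a\circ y)=\kappa(a)\,dy$, so $\kappa(a)=0$. ∎

## References

[Co] P. M. Cohn, *On homomorphic images of special Jordan algebras*, Canad. J. Math. 6 (1954).

[CQ] J. Cuntz, D. Quillen, *Algebra extensions and nonsingularity*, J. Amer. Math. Soc. 8 (1995).

[DH] V. Dotsenko, I. R. Hentzel, *On the conjecture of Kashuba and Mathieu about free Jordan algebras*, arXiv:2507.00437.

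[Ei] D. Eisenbud, *The Geometry of Syzygies*, Springer, 2005.

[Gl] C. M. Glennie, *Some identities valid in special Jordan algebras but not valid in all Jordan algebras*, Pacific J. Math. 16 (1966).

[GLP] L. Gruson, R. Lazarsfeld, C. Peskine, *On a theorem of Castelnuovo, and the equations defining space curves*, Invent. Math. 72 (1983).

[KM] I. Kashuba, O. Mathieu, *On the free Jordan algebras*, Adv. Math. 383 (2021); arXiv:1910.06841.

[Lo] J.-L. Loday, *Cyclic Homology*, 2nd ed., Springer, 1998.

[MS] F. Mashurov, B. Sartayev, *A polynomial criterion for Jordan elements in a free associative algebra*, arXiv:2609.08314.

[Re] C. Reutenauer, *Free Lie Algebras*, Oxford University Press, 1993.

[Ro] D. P. Robbins, *Jordan elements in a free associative algebra, I*, J. Algebra 19 (1971).

[Sh] I. P. Shestakov, *Quantization of Poisson superalgebras and speciality of Jordan Poisson superalgebras*, Algebra and Logic 32 (1993).

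[Ze] E. I. Zelmanov, *On prime Jordan algebras. II*, Sibirsk. Mat. Zh. 24 (1983).
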